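\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[prop]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\OO}{{\rm O}}
\newcommand{\T}{\mathsf T}

\title{\Large\bfseries Finite size corrections in the bulk for $\beta$ ensembles\\ with a general potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
For a $\beta$ ensemble on the line with a regular one-cut analytic potential, the bulk scaled correlations are known to converge to those of the ${\rm Sine}_\beta$ process. For every $\beta>0$ we establish the complete large $N$ expansion of the correlation functions and spacing distributions, pointwise and at a fixed energy. It is a sum of harmonics. The $k$-th harmonic is of order $N^{-2k^2/\beta}$ and carries a series in $1/N$, whose terms are differential operators applied to a single function that does not depend on the potential. For the density we evaluate the leading amplitude and phase of every harmonic. It follows that the optimal rate in bulk universality is $N^{-\min(1,2/\beta)}$. After unfolding, the non-oscillatory correction starts at order $N^{-2}$ and has the second derivative form found by Forrester and Shen for the circular ensembles, with the potential entering through one explicit constant.
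\end{abstract}

\section{Introduction}

\subsection{Bulk scaling for the GUE and for general potentials}
Scale the Gaussian unitary ensemble (GUE) to have limiting density $\rho(y)=\frac2\pi\sqrt{1-y^2}$, and put $u(y)=\int_{-1}^y\rho$. At a fixed $E\in(-1,1)$ the eigenvalue density satisfies \cite{GFF05}
\begin{equation}\label{gue}
\frac{\rho_{(1),N}(E)}{N\rho(E)}=1-\frac{\cos 2\pi Nu(E)}{4N(1-E^2)^{3/2}}+\OO(N^{-2}).
\end{equation}
For the Gaussian symplectic ensemble the oscillation is larger, of order $N^{-1/2}$ \cite{FFG06}. The circular $\beta$ ensemble is rotation invariant and has no such oscillation. For that ensemble, Forrester and Shen \cite{FS25} found that the bulk scaled generating function of the spacing distributions has the large $N$ form
\begin{equation}\label{fs}
\mathcal P_\beta(s;\xi)-\frac1{6\beta N^2}\frac{d^2}{ds^2}\Big(s^2\mathcal P_\beta(s;\xi)\Big)+\cdots .
\end{equation}
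They proved this for $\beta=1,2,4$, and for the two-point function ($\xi=0$) with $\beta$ even, and conjectured it for all $\beta$. The limit $\mathcal P_\beta$ is universal. We ask how much of the structure in (\ref{gue}) and (\ref{fs}) is universal too.

Fix $\beta>0$ and consider the probability density function (PDF) proportional to
\begin{equation}\label{pdf}
\prod_{l=1}^Ne^{-\beta NV(y_l)}\prod_{1\le j<k\le N}(y_k-y_j)^\beta,\qquad y_1<\dots<y_N .
\end{equation}
We assume that $V$ is real analytic with $\liminf_{|y|\to\infty}V(y)/\log|y|>1$, and that it is \emph{regular one-cut}. After an affine change of variables this means that the equilibrium density $\rho$ is $\sqrt{1-y^2}$ times a positive function on $[-1,1]$, and that $V(y)-\int\log|y-y'|\rho(y')dy'$ attains its minimum only on $[-1,1]$. The Gaussian case is $V=y^2$.

With $u(y)=\int_{-1}^y\rho$ and $q=u(E)$, the unfolded eigenvalues about $E$ are
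\begin{equation}\label{unf}
x_l=N\big(u(y_l)-q\big).
\end{equation}
Given $n\ge1$ and a bounded function $c$ of $n-1$ integers, define a measure $R_N$ on $\mathbb R^n$ by
\begin{equation}\label{Ff}
R_N(f)=\E F_f,\qquad F_f=\sum_{i_1<\dots<i_n}c(i_2-i_1,\dots,i_n-i_1)\,f(x_{i_1},\dots,x_{i_n}).
\end{equation}
For $c=1$, which is always the choice when $n=1$, its density is the $n$-point correlation function on $x_1<\dots<x_n$. For $n=2$ and $c(i)=(1-\xi)^{i-1}$ with $|1-\xi|\le1$, it is the generating function of the spacing distributions.

\subsection{Relationship to earlier work}
The ${\rm Sine}_\beta$ process was constructed as the bulk limit of the Gaussian case by Valk\'o and Vir\'ag \cite{VV09}; we normalise it to unit density. Universality for (\ref{pdf}) was proved by Bourgade, Erd\H os and Yau \cite{BEY12,BEY14}, and by transport methods by Shcherbina \cite{Sh14} and Bekerman, Figalli and Guionnet \cite{BFG15}. See \cite{BH26} for a recent approach through loop equations. These works identify the limit. We know of no earlier determination, for general $\beta$, of the order of the error or of any correction term.

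For macroscopic statistics the $1/N$ expansion is known to all orders \cite{Jo98,BG13}, but it does not see the oscillation in (\ref{gue}). For local statistics, expansions have relied on exact formulas. When $\beta=2$ they follow from Riemann--Hilbert analysis \cite{DKMVZ99,EM03}. For even $\beta$, Desrosiers and Forrester \cite{DF06} used $\beta$-dimensional integrals to find the oscillatory terms of the Gaussian and Laguerre densities, up to an error $\OO(1/N)$. Their exponents $2k^2/\beta$ are those suggested by Haldane's harmonic fluid theory \cite{Ha81}. The related prediction for the decay of the ${\rm Sine}_\beta$ pair correlation has recently been confirmed at leading order \cite{As26}. Corrections expressed as derivatives of the limit were found at the soft edge, for $\beta=1,2,4$, by Bornemann \cite{Bo24}.

Our proof borrows the transport vector field from \cite{Sh14,BFG15} and the loop equation recursion from \cite{Jo98,BG13}. It passes through the Stieltjes--Wigert ensemble, in which the pair factor is a hyperbolic sine. Macroscopic expansions for such models are studied in \cite{BMS11,BGK16}. For $\beta=2$ the bulk state is known to be periodic; see \cite{TK14,Fo22}.

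\subsection{Summary of results}
Introduce the operators, acting on tempered distributions on $\mathbb R^n$,
\begin{equation}\label{Dl}
D_l=-\sum_{a=1}^n\frac{\partial}{\partial x_a}x_a^l\quad(l\ge0),\qquad [D_l,D_{l'}]=(l-l')D_{l+l'-1}.
\end{equation}
Let $\mathcal A_j$ be the span of the non-empty products $D_{l_1}\cdots D_{l_p}$ with $l_1+\dots+l_p\le j$, and let $\mathcal A_{-1}=0$. Put $\alpha_k=2k^2/\beta$. Our main result, Theorem \ref{main}, is the expansion to all orders
\begin{equation}\label{exp}
R_N\sim\sum_{k\in\mathbb Z}\frac{(-1)^ke^{2\pi ik(Nu(E)-\mu(E))}}{\big(4\pi N\rho(E)(1-E^2)\big)^{\alpha_k}}\bigg(1+\sum_{j=1}^\infty\frac{\mathcal D_{k,j}}{N^j}\bigg)\sigma_k .
\end{equation}
Here $\sigma_0$ is the ${\rm Sine}_\beta$ limit, and no $\sigma_k$ depends on $V$ or $E$. The operators $\mathcal D_{k,j}\in\mathcal A_j$ do not depend on $n$ or $c$, and
\begin{equation}\label{mu0}
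\mu(y)=\frac1{\pi^2}\Big(\frac12-\frac1\beta\Big)\int_{-1}^1\log\bigg(\frac{1-yy'+\sqrt{(1-y^2)(1-y'^2)}}{|y-y'|}\bigg)\frac{\rho'(y')}{\rho(y')}\,dy' .
\end{equation}
Proposition \ref{amp} evaluates every $\sigma_k$ for $n=1$. This extends the formula of \cite{DF06} to all $\beta$ and $V$, and shows that $N^{-\min(1,2/\beta)}$ is the optimal rate in bulk universality (Corollary \ref{rate}). Proposition \ref{second} shows that (\ref{fs}) holds for the unfolded non-oscillatory part of (\ref{exp}), with $1/N^2$ replaced by $\Lambda(E)/N^2$, where
\begin{equation}\label{Lam}
\Lambda(E)=\frac1{2\pi^2\rho(E)^2}\bigg(\frac3{(1-E^2)^2}-\frac{\rho''(E)}{\rho(E)}+\frac32\frac{\rho'(E)^2}{\rho(E)^2}\bigg).
\end{equation}

In Section \ref{S2} we deform (\ref{pdf}), at fixed $N$, into a Stieltjes--Wigert ensemble with a large parameter $M$, and derive a differential equation for the local statistics along the way. In Section \ref{S3} we show that the local statistics of the latter ensemble depend on $N$ and $M$ only through $m=M/N$, up to a translation, and are periodic. This turns the differential equation into one in $m$, and the exponents $\alpha_k$ are its indices at $m=0$. Section \ref{S4} carries the expansion back to (\ref{pdf}), and Section \ref{S5} computes the leading terms. A standard concentration bound is proved in Appendix A.

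For distributions, $Z=\OO(N^{-A})$ means $|Z(f)|\le N^{-A}\|f\|$ for a Schwartz seminorm that may depend on $A$. We write $\OO(N^{-\infty})$ if a bound holds for every $A$, and similarly for powers of $m$. The sign $\sim$ between a distribution and a series means that, for every $A$, all sufficiently long partial sums have error $\OO(N^{-A})$. The letter $\varepsilon$ denotes positive constants which may change from line to line. All estimates are uniform for $E$ in compact subsets of $(-1,1)$.

\section{Loop equations along a path of ensembles}\label{S2}

\subsection{Three families}
We use three one-parameter families of PDFs, each proportional to
\begin{equation}\label{gen}
\exp\Big(\beta\sum_{j<k}w(y_k-y_j)-\sum_l(\beta NV+U)(y_l)\Big).
\end{equation}
In each, $\rho$ denotes the equilibrium probability density, so that $V-w*\rho$ is constant on its support. We write $u$ for its distribution function and $t$ for the parameter, and a dot for $\partial_t$. The number $q$ is kept fixed, and $E_t$ is the point where $u=q$. Then (\ref{unf}) and (\ref{Ff}) define a measure $R_t$, which is unaffected by increasing changes of the variable $y$. Each family comes with a closed neighbourhood $J$ of the support.

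\medskip\noindent
{\bf (S) The Stieltjes--Wigert family.} Here $w=\log|\sinh y|$, $V=y^2/M$ and $U=0$. With $M=2\log\cosh L$ and $z=z(y)=\cosh y/\cosh L$,
\begin{equation}\label{rhoS}
\rho(y)=\frac{2}{\pi M}\arccos z,\qquad |y|\le L .
\end{equation}
To check this, note that $\partial_L(M\rho)=\frac2\pi\tanh L\cdot z/\sqrt{1-z^2}$. Taking $\sinh y$ as integration variable shows that this has mass $2\tanh L$, and that its convolution with $\coth$ is $0$ for $|y|<L$ and $2\tanh L\cdot z/\sqrt{z^2-1}$ for $y>L$. Integrating in $L$, we find that $\rho$ has mass one and that $M(V-w*\rho)'$ equals $0$ on the support and $2\operatorname{arccosh}z$ for $y>L$.

We take $M_0\le M\le\log^3N$ and $t=1+\log(M/M_0)$, with a large constant $M_0$ chosen below. We restrict the particles to $|y|\le\log^4N$ and put $J=[-L-1,L+1]$. Since $M\rho\le1$, we have $L-|E_t|\ge\varepsilon M$.

\medskip\noindent
{\bf (I) The interpolating family.} Take (S) with $M=M_0$. Let $\phi$ be the M\"obius function of $e^{2y}$ that sends $-L,E_1,L$ to $-1,E,1$. Since
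\begin{equation}\label{mob}
\sinh^2(y-y')=\frac{(\phi(y)-\phi(y'))^2}{\phi'(y)\phi'(y')},
\end{equation}
in the variable $\phi(y)$ this ensemble has the form (\ref{gen}) with $w=\log|y|$. Its potentials $V_1,U_1$ are analytic near $[-1,1]$, and its equilibrium density $\rho_1$ is regular one-cut. Denote the data of (\ref{pdf}) by $V_0,\rho_0$. For $0\le t\le1$ take
\[
w=\log|y|,\qquad V=(1-t)V_0+tV_1,\qquad U=tU_1,\qquad \rho=(1-t)\rho_0+t\rho_1,
\]
with the particles restricted to a small neighbourhood $J$ of $[-1,1]$. Then $E_t=E$ throughout.

\medskip\noindent
{\bf (C) The circular family.} This is needed only in Section \ref{S5}. Here $J=\mathbb R/\mathbb Z$, $V=U=0$, $\rho=1$, $x_l=Ny_l$ with $|y_l|\le\frac12$, and
\begin{equation}\label{wC}
w(y)=-\sum_{l\ge1}\frac{\coth(\pi^2l/M)}{l}\cos2\pi ly,\qquad t=M\in[0,\log^2N].
\end{equation}
At $M=0$ it is the circular $\beta$ ensemble.

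\medskip
Write $\nu=\sum_l\delta_{y_l}-N\rho\,dy$. The following bound is proved in Appendix A.

\begin{prop}\label{apriori}
Fix $\delta>0$. Uniformly in each family, with probability $1-\OO(N^{-\infty})$, we have $|\nu(I)|\le N^{2/3}$ for all intervals $I$, and all particles lie within $\delta$ of the support.
\end{prop}

The last assertion is well known for (\ref{pdf}) on the whole line \cite[Prop.~2.1]{BG13}. So, up to errors $\OO(N^{-\infty})$ in total variation, (I) starts at (\ref{pdf}) and ends where (S) starts.

\subsection{The loop equation}
For a smooth function $\psi$ put $\partial_\psi=\sum_l\psi(y_l)\partial/\partial y_l$ and
\[
\Delta\psi(y,y')=(\psi(y)-\psi(y'))w'(y-y'),\qquad \psi^\sharp=(1-\tfrac\beta2)\psi'-U'\psi,
\]
\[
\Xi\psi=\int\Delta\psi(\cdot,y')\rho(y')dy'-V'\psi .
\]
The flow of $\psi$ preserves the order of the particles. Changing variables along it gives
\begin{equation}\label{ibp}
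\E[\partial_\psi F+\mathcal J_\psi F]=0,\qquad 
\mathcal J_\psi=\sum_l(\psi^\sharp-\beta NV'\psi)(y_l)+\frac\beta2\sum_{j,l}\Delta\psi(y_j,y_l),
\end{equation}
for smooth functions $F$ of the ordered particles. By the equilibrium condition,
\begin{equation}\label{Jc}
\mathcal J_\psi=\beta N\nu(\Xi\psi)+N\int\psi^\sharp\rho+\nu(\psi^\sharp)+\frac\beta2\nu^{\otimes2}(\Delta\psi).
\end{equation}
We will specify $\psi$ only on $J$, and tacitly cut it off near the ends of $J$. By Proposition \ref{apriori} this matters only on an event of probability $\OO(N^{-\infty})$, on which all quantities are polynomially bounded. We omit the resulting errors from the notation.

There is an operator $\T$ with $\Xi\T h=-h/\beta+{\rm const}$ on $J$. For (I) and (S) respectively,
\begin{align}
\T h(y)&=\frac{\sqrt{1-y^2}}{\beta\pi^2\rho(y)}\int_{-1}^1\frac{h(y')-h(y)}{y'-y}\frac{dy'}{\sqrt{1-y'^2}},\label{TI}\\
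\T h(y)&=\frac{\sqrt{1-z(y)^2}}{\beta\pi^2\rho(y)}\int_{-L}^L\frac{h(y')-h(y)}{\sinh(y'-y)}\frac{dy'}{\sqrt{1-z(y')^2}}.\label{TS}
\end{align}
On the support, (\ref{TI}) is the classical inversion of the finite Hilbert transform. Formula (\ref{TS}) is the same inversion in the variable $e^{2y}$; by (\ref{mob}) this substitution alters $\Xi\psi$ only by a constant. Both prefactors continue analytically to $J$, the second because $\sqrt{1-z^2}/\arccos z$ is analytic for $z>-1$. So the identity holds on $J$ for analytic $h$, and by approximation for smooth $h$. For (C), $\T$ multiplies $e^{2\pi ily}$ by $\frac{i}{\beta\pi}\tanh(\pi^2l/M)$ and annihilates constants.

Call a function on $J^r$ \emph{tame} if it and each of its derivatives is bounded by a constant times a power of $1+M$, where $M=0$ for (I). The formulas show that $\T$, $\Delta$ and $\sharp$ preserve tameness. On the support, integration by parts gives
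\begin{equation}\label{G}
\rho\,\T h=\int G(\cdot,y')h'(y')dy',\qquad G(y,y')=\frac1{\beta\pi^2}\log\coth\frac{|X(y)-X(y')|}2,
\end{equation}
where $X=\operatorname{artanh}y$ for (I) and $X=\operatorname{artanh}(\tanh y/\tanh L)$ for (S). For (C) the kernel is instead
\begin{equation}\label{GC}
G(y,y')=\frac1{\beta\pi^2}\sum_{l\ge1}\frac{\tanh(\pi^2l/M)}l\cos2\pi l(y-y').
\end{equation}
A further integration by parts gives
\begin{equation}\label{mu}
\int(\T h)^\sharp\rho=\int\mu h',\qquad \mu(y)=\int G(y,y')\Big(\big(\tfrac\beta2-1\big)\frac{\rho'}\rho-U'\Big)(y')\,dy' .
\end{equation}
At the start of (I) this is (\ref{mu0}).

Regard $\mu$ and $G$ as functions of $u$ and $(u,u')$. The function $g=G+\frac1{\beta\pi^2}\log|u-u'|$ is smooth near $(q,q)$. Let $\mu_l$ and $g_{ll'}$ be the Taylor coefficients of $\mu$ at $q$ and of $g$ at $(q,q)$, and put
\begin{equation}\label{Om}
\Omega_j=\mu_jD_j+\frac12\sum_{l+l'=j}g_{ll'}D_lD_{l'} .
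\end{equation}
These quantities agree where (I) meets (S). In (S) we have $z=\OO(e^{-\varepsilon M})$ for $u$ near $q$. Hence, there and with all derivatives,
\begin{equation}\label{ginf}
\mu=\OO(e^{-\varepsilon M}),\qquad g=\frac1{\beta\pi^2}\log\Big((u-u')\coth\frac{M(u-u')}2\Big)+\OO(e^{-\varepsilon M}).
\end{equation}
In particular $e^{\beta\pi^2g_{00}}$ is $2/M+\OO(e^{-\varepsilon M})$ in (S), while in (I) it equals $2\rho(E)(1-E^2)$, which is linear in $t$. We may therefore choose $M_0$ so large that
\begin{equation}\label{mono}
g_{00}\ \text{is non-increasing along (I) and (S).}
\end{equation}

\subsection{A differential equation for the local statistics}
The total variation of $R_t$ is $\OO(N^n)$. Multiplying it by a smooth cutoff to $|x|\le\sqrt N$ therefore changes it by $\OO(N^{-\infty})$. We include this cutoff in the definition of $R_t$, so that only particles near $E_t$ are involved. Terms in which it is differentiated are also $\OO(N^{-\infty})$.

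\begin{prop}\label{flow}
For each family there are operators $\mathcal B_j(t)\in\mathcal A_j$, independent of $N,n,c$, such that uniformly in $t$
\begin{equation}\label{floweq}
\partial_tR_t\sim\sum_{j\ge0}N^{-j}\mathcal B_j(t)R_t,\qquad \mathcal B_j\equiv\dot\Omega_j\pmod{\mathcal A_{j-1}}.
\end{equation}
Their coefficients are real, continuous in $t$, and bounded by powers of $2+M$.
\end{prop}

\begin{proof}
\emph{Transport.} Let $v=-\beta\T\dot V$. For (I) and (S), the measures $\dot\rho$ and $-(\rho v)'$ both have mass zero and potential $\dot V+{\rm const}$ on the support. Their difference has zero energy, so they are equal. Thus $\dot u+\rho v=0$, which is trivially true for (C) as well. Any function $F$ of the unfolded positions of bulk particles therefore satisfies $\partial_tF=-\partial_vF$. With $p_t$ the PDF, (\ref{ibp}) gives $\partial_t\E F={\rm Cov}(\mathcal J_v+\partial_t\log p_t,F)$. By (\ref{Jc}) the random terms of order $N$ cancel, leaving
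\begin{equation}\label{cov}
\partial_t\E F={\rm Cov}\big(\nu(h_1)+\nu^{\otimes2}(h_2),F\big),\qquad h_1=v^\sharp-\dot U,\quad h_2=\tfrac\beta2(\Delta v+\dot w).
\end{equation}
Both $h_1$ and $h_2$ are tame.

\emph{Recursion.} With $\psi=\T h$, equations (\ref{ibp}) and (\ref{Jc}) read
\begin{equation}\label{rec}
\E[\nu(h)\Phi]=\E\Big[\frac1N\partial_\psi\Phi+\Big(\int\psi^\sharp\rho+\frac1N\nu(\psi^\sharp)+\frac\beta{2N}\nu^{\otimes2}(\Delta\psi)\Big)\Phi\Big].
\end{equation}
We take for $\Phi$ a product of $F_f$ and factors $\nu(\tilde h)$, on which the derivative acts by
\begin{equation}\label{der}
\frac1N\partial_\psi\nu(\tilde h)=\int\rho\psi\tilde h'+\frac1N\nu(\psi\tilde h'),\qquad
\frac1N\partial_\psi F_f=F_{\tilde f},\quad \tilde f=\sum_a(\rho\psi)\Big|_{u=q+x_a/N}\frac{\partial f}{\partial x_a}.
\end{equation}
Taylor expansion writes $\tilde f$, to any order, as a combination of the functions $N^{-l}\sum_ax_a^l\partial f/\partial x_a$. These correspond to $N^{-l}D_l$ acting on $R_t$.

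By linearity and approximation, (\ref{rec}) applies in the first variable of any term $N^{-j}\E[\nu^{\otimes r}(H)F_f]$ with $r\ge1$ and $H$ tame. Apart from Taylor remainders, it replaces this by finitely many terms of the same kind. In each of them, either $r$ has decreased, or $j$ has increased and $r$ has grown by at most one. So $j-2r/3$ increases by at least $1/3$. By Proposition \ref{apriori} such a term is $\OO(N^{n+1-j+2r/3})$. After finitely many steps only terms with $r=0$ and terms $\OO(N^{-A})$ remain.

Apply this to (\ref{cov}). The terms in which $F_f$ is never differentiated reproduce the expansion of $\E[\nu(h_1)+\nu^{\otimes2}(h_2)]\,\E F_f$, and cancel in the covariance. The others define $\mathcal B_j$. It lies in $\mathcal A_j$ because each $D_l$ comes with $N^{-l}$.

\emph{Leading part.} Modulo $\mathcal A_{j-1}$, only those terms count in which all powers of $1/N$ come from the Taylor expansion. Drop the other powers of $1/N$. By (\ref{G}) and (\ref{mu}), the recursion becomes Gaussian integration by parts for a field with mean $\int\mu h'$ and covariance $\iint Gh'\tilde h'$, together with the term $F_{\tilde f}$. Hence $\mathcal B_j\equiv a_jD_j+\sum_{l+l'=j}b_{ll'}D_lD_{l'}$, with the Taylor coefficients in $u$ of
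\[
a=\rho\T\Big(h_1+2\int\mu(y')\partial_{y'}h_2(\cdot,y')dy'\Big),\qquad b=(\rho\T\otimes\rho\T)h_2 .
\]
The recursion without the factor $F_f$ shows that, for bounded $t$, the moments of $\nu$ converge to those of this Gaussian field. Use (\ref{cov}) with $F=\nu(\varphi\circ u)$ and with its square, where $\varphi'\in C_c^\infty(0,1)$. Integrating in $t$ and letting $N\to\infty$ gives
\[
\partial_t\int\mu\varphi'\,du=\int a\varphi'\,du,\qquad \partial_t\iint G\,\varphi'\!\otimes\varphi'\,du\,du'=2\iint b\,\varphi'\!\otimes\varphi'\,du\,du' .
\]
Thus $a=\dot\mu$ and $b=\frac12\dot g$. For (C) take $\varphi$ periodic, and note that $a,b,\mu,G$ have mean zero in each variable.
\end{proof}

\begin{prop}\label{scale}
For the family (S) we have $\mathcal B_j=M^j\mathcal C_j+\OO(e^{-\varepsilon M})$ coefficientwise, where $\mathcal C_j\in\mathcal A_j$ depends only on $\beta$. In particular $\mathcal C_0=-D_0^2/(2\beta\pi^2)$.
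\end{prop}

\begin{proof}
Put $m=M/N$, $\bar\rho=M\rho$ and $\bar\T=\T/M$. Equations (\ref{rec}) and (\ref{der}) keep their form when $(1/N,\rho,\T)$ is replaced by $(m,\bar\rho,\bar\T)$, the unfolded variable being $x=m^{-1}\int_{E_t}^y\bar\rho$. Also $v=\beta\bar\T(y^2)$. So $M^{-j}\mathcal B_j$ is the coefficient of $m^j$ in a recursion that involves $L$ only through $z$ and the range of integration. Setting $z=0$ and $L=\infty$ gives a limiting recursion with $\bar\rho=1$ and $v=y$. It is translation invariant, as are its initial data $h_1={\rm const}$ and $h_2=\frac\beta2(y-y')\coth(y-y')$.

Since $\nu$ has mass zero, $\nu^{\otimes r}(H)$ and the output of the recursion depend only on $\partial_1\cdots\partial_rH$. Say that $H$ is localised at $p$ if this function and each of its derivatives is $\OO(M^Ce^{-\varepsilon\max_a|y_a-p|})$ for some $C$. The kernel $y/\sinh y$ in (\ref{TS}) decays exponentially, and $dy/\sqrt{1-z^2}$ has bounded mass on unit intervals. Also
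\[
\partial_y\partial_{y'}\Delta\psi=\frac{\psi'(y)+\psi'(y')}{\sinh^2(y-y')}-2\big(\psi(y)-\psi(y')\big)\frac{\cosh(y-y')}{\sinh^3(y-y')}
\]
is smooth and decays exponentially off the diagonal. It follows that every step of the recursion preserves localisation at $p$. It also follows that, on localised functions, each step differs from its limiting version by $\OO(M^Ce^{-\varepsilon(L-|p|)})$.

By a partition of unity in the first variable, split $h_1'$ and $\partial_1\partial_2h_2$ into pieces localised at the points $p\in E_t+\mathbb Z$. Each contribution to $\mathcal B_j$ involves at least one Taylor expansion at $E_t$, so the piece at $p$ contributes $\OO(M^Ce^{-\varepsilon|p-E_t|})$. The same holds, without the factor $M^C$, in the limiting recursion. Discard the pieces with $|p-E_t|>\frac12(L-|E_t|)$, and pass to the limiting recursion in the others. Both errors are $\OO(e^{-\varepsilon M})$, and the sum of the limiting contributions defines $\mathcal C_j$. The value of $\mathcal C_0$ follows from (\ref{floweq}) and (\ref{ginf}).
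\end{proof}

\section{The bulk of the Stieltjes--Wigert ensemble}\label{S3}

\subsection{Independence of the boundary conditions}
Let $m\to0$, and put $K=\lfloor m^{-1}\log^{3/2}(1/m)\rfloor$ and $d=m^{-3/4}$. Note that $e^{-\varepsilon mK}=\OO(m^\infty)$. On increasing sequences $(s_i)_{|i|\le2K}$ consider the weight
\begin{equation}\label{W}
W(s)=\prod_{i<j}\big(1-e^{-2m(s_j-s_i)}\big)^\beta\prod_ie^{-\beta m(s_i-i)^2}
\ \propto\ \prod_{i<j}\sinh^\beta m(s_j-s_i)\prod_ie^{-\beta ms_i^2}.
\end{equation}
Let $Q^\omega$ be the law it gives to $(s_i)_{|i|\le K}$ when $\omega=(s_i)_{K<|i|\le2K}$ is held fixed. Call a law of $(s_i)_{|i|\le2K}$ \emph{proper} if it is within $\OO(m^\infty)$, in total variation, of a law such that
\begin{itemize}
\item[(a)] $|s_i-i|\le d$ for all $i$, with probability $1-\OO(m^\infty)$;
\item[(b)] the conditional law given $\omega$ is $Q^\omega$.
\end{itemize}

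\begin{prop}\label{local}
Let $\Phi$ be a function of $(s_i)_{|i|\le1/m}$ with supremum and Lipschitz constant at most one. Its expectations under any two proper laws differ by $\OO(m^\infty)$.
\end{prop}

\begin{proof}
By Markov's inequality it suffices to compare $Q^\omega$ and $Q^{\omega'}$ when (a) holds for both. Each factor of $W$ depends on one coordinate, or is a log-concave function of a difference of two. Hence $W(s\wedge s')W(s\vee s')\ge W(s)W(s')$. Holley's inequality for densities \cite[Th.~2.2]{KR80} states that $p$ is stochastically dominated by $p'$ whenever $p(s\wedge s')p'(s\vee s')\ge p(s)p'(s')$. So $Q^\omega$ is stochastically increasing in $\omega$.

Put $\omega''=\omega+2d$, which dominates both $\omega$ and $\omega'$. The translate of $Q^\omega$ by $2d$ has an increasing density with respect to $Q^{\omega''}$, proportional to $e^{4\beta md\sum s_i}$, and so dominates it. Therefore under $Q^{\omega''}$, with probability $1-\OO(m^\infty)$, the configuration lies in the convex set
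\[
\mathcal G=\{s:\ |s_i-i|\le3d\text{ for all }|i|\le2K\}.
\]
We compare $Q^\omega$ with $Q^{\omega''}$; the argument for $Q^{\omega'}$ is the same. Couple the two configurations so that $s\le s''$.

Put $y_i=ms_i$ and $\Psi_0(y)=1/\cosh\theta y$, with $\theta$ a small constant. Let $\Psi=\chi(y/(mK))\Psi_0$, where $\chi$ is smooth, equal to one on $[-\frac12,\frac12]$ and supported in $[-\frac34,\frac34]$. The flow of $\Psi$ does not move the fixed particles. So, as in (\ref{ibp}), the smooth function
\[
\mathcal J=\sum_i\Big((1-\tfrac\beta2)\Psi'(y_i)-\frac{2\beta}my_i\Psi(y_i)\Big)+\frac\beta2\sum_{i,j}\Delta\Psi(y_i,y_j),
\]
with $w'=\coth$ and sums over all $4K+1$ particles, has mean zero under both laws.

We estimate $\partial\mathcal J/\partial y_i$ on $\mathcal G$, for every $|i|\le2K$. We have $|\partial_y\partial_{y'}\Delta\Psi|\le C\Psi_0(y)e^{-|y-y'|}$. So the sum over $j$ may be replaced by $m^{-1}\int_{-b}^bdy'$, where $b=m(2K+\frac12)$, with an error $\OO(d\,\Psi_0(y_i))$. On the support of $\Psi$ we have ${\rm p.v.}\!\int_{-b}^b\coth(y-y')dy'=2y+\OO(m^\infty)$, so the terms containing $\Psi'$ cancel. This leaves
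\[
\frac m\beta\frac{\partial\mathcal J}{\partial y_i}=-2\Psi_0(y_i)-{\rm p.v.}\!\int_{\mathbb R}\frac{\Psi_0(y_i)-\Psi_0(y')}{\sinh^2(y_i-y')}dy'+\OO\big(md\,\Psi_0(y_i)\big)+\OO(m^\infty).
\]
The integral is $\OO(\theta^2\Psi_0(y_i))$, and $md\to0$. For small $\theta$ the right hand side is thus at most $-\Psi_0(y_i)+\OO(m^\infty)$.

On $\mathcal G$ we have $\Psi_0(y_i)\ge\frac12$ for $|i|\le1/m$. Integrating along the segment from $s$ to $s''$ gives
\[
\mathcal J(s'')-\mathcal J(s)\le-\frac\beta2\sum_{|i|\le1/m}(s_i''-s_i)+\OO(m^\infty)\qquad(s,s''\in\mathcal G).
\]
The left hand side has mean zero and is always polynomially bounded. Hence $\E\sum_{|i|\le1/m}|s_i''-s_i|=\OO(m^\infty)$.
\end{proof}

Consider (S) with $M/\log^2N$ bounded above and below, and put $m=M/N$. For a label $i_0$ with $|i_0-Nq|\le1/m$, the sequence
\[
s_i=y_{i_0+i}/m+(N+1)/2-i_0
\]
has a proper law. Indeed $K=o(N)$, so (a) follows from Proposition \ref{apriori} and (\ref{rhoS}). For (b), write the PDF in the first form of (\ref{W}). The particles with $|i|>2K$ change the conditional density by a factor $1+\OO(N^2e^{-mK})$.

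Use this law with $N=\lceil m^{-1}\log^2m\rceil$ and $i_0=\lceil N/2\rceil$ to define
\begin{equation}\label{Sm}
S_m(f)=\sum_{r\in\mathbb Z}\E\sum_{0=i_1<\dots<i_n\le1/m}c(i_2,\dots,i_n)f(s_{i_1}+r,\dots,s_{i_n}+r).
\end{equation}
Then $S_m=\OO(m^{-n})$, and $S_m$ is exactly periodic under translation by $\mathbf 1=(1,\dots,1)$.

\begin{cor}\label{RS}
For (S) with $M/\log^2N$ bounded above and below, and $m=M/N$,
\[
R_t(x)=S_m\big(x+(Nq+\tfrac12)\mathbf 1\big)+\OO(m^\infty).
\]
\end{cor}

\begin{proof}
By Proposition \ref{apriori} and the decay of $f$, the terms of (\ref{Ff}) with $|i_1-Nq|>1/m$ or $i_n-i_1>1/m$ contribute $\OO(m^\infty)$, as do the corresponding terms on the right hand side. In the others take $i_0=i_1$. By (\ref{rhoS}) we have $x_{i_0+i}=s_i+i_0-Nq-\frac12+\OO(m^\infty)$. Now apply Proposition \ref{local} to each term.
\end{proof}

\subsection{Expansion for small $m$}
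Call a distribution a $k$-th harmonic if translation of its argument by $a\mathbf 1$ multiplies it by $e^{2\pi ika}$, for all real $a$. On such a distribution $D_0=-2\pi ik$ and $\mathcal C_0=\alpha_k$.

\begin{prop}\label{small}
There are $k$-th harmonics $\sigma_{k,j}$, depending only on $\beta,n,c$, such that
\begin{equation}\label{Sexp}
S_m\sim\sum_{k\in\mathbb Z}\Big(\frac m{4\pi}\Big)^{\alpha_k}\sum_{j\ge0}m^j\sigma_{k,j},\qquad j\sigma_{k,j}=\sum_{i=1}^j\mathcal C_i\sigma_{k,j-i}.
\end{equation}
\end{prop}

\begin{proof}
Take $q=\frac12$ and an odd $N$ close to $m^{-1}\log^2m$. Propositions \ref{flow} and \ref{scale} and Corollary \ref{RS} give, for $m\le m'\le2m$,
\[
S_{m'}-S_m\sim\sum_{j\ge0}\int_m^{m'}r^j\mathcal C_jS_r\,\frac{dr}r .
\]
Fix $k_0$ and $A>\alpha_{k_0}+1$. Replace $S_m$ by its average over $[m,m+m^B]$, with $B$ large. By the last display this changes $S_m$ by $\OO(m^A)$, and the average, which is still periodic, satisfies
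\begin{equation}\label{ode}
m\partial_mS_m=\mathcal C_0S_m+\sum_{1\le j\le j_0}m^j\mathcal C_jS_m+\OO(m^A).
\end{equation}

Let $\eta$ be the sum of the $n$ Fourier variables. Let $\Pi_k$ be a smooth Fourier multiplier in $\eta$, equal to one near $2\pi k$ and supported in $|\eta-2\pi k|<\pi$. The Fourier transform of a periodic distribution is supported on $\eta\in2\pi\mathbb Z$, and $\Pi_k$ extracts its $k$-th harmonic. The $\mathcal C_j$ act locally in Fourier space, so they commute with $\Pi_k$ on such distributions. Thus (\ref{ode}) holds for each $Z_m=\Pi_kS_m$ with $|k|\le k_0$, and for the tail $Z_m=S_m-\sum_{|k|\le k_0}\Pi_kS_m$.

The propagator of $m\partial_m-\mathcal C_0$ from $r$ down to $m<r$ is the Fourier multiplier $(m/r)^{\eta^2/(2\beta\pi^2)}$. On the $k$-th harmonic it equals $(m/r)^\alpha$ with $\alpha=\alpha_k$. On the tail it is $\OO((m/r)^\alpha)$ with $\alpha=\alpha_{k_0}$, since this bound holds for the multiplier and its derivatives on $|\eta|\ge2\pi(k_0+\frac12)$.

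If $Z_m=\OO(m^\gamma)$ with $\gamma\le\alpha$, then $(m\partial_m-\mathcal C_0)Z_m=\OO(m^{\gamma+1})$. Variation of constants improves the bound to $Z_m=\OO(m^{\min(\gamma+1,\alpha)-1/2})$. Starting from $\gamma=-n$, we reach $Z_m=\OO(m^{\alpha-1/2})$ in finitely many steps. This disposes of the tail, as $k_0$ is arbitrary.

For the $k$-th harmonic we now have $m\partial_m(m^{-\alpha_k}Z_m)=\OO(m^{1/2})$, so $m^{-\alpha_k}Z_m$ has a limit as $m\to0$. Repeated integration of (\ref{ode}) from $0$ gives (\ref{Sexp}) up to $\OO(m^A)$. The coefficients are limits of $k$-th harmonics, and so are $k$-th harmonics.
\end{proof}

\section{Bulk scaling expansion for a general potential}\label{S4}
Put $\sigma_k=\sigma_{k,0}$.

\begin{thm}\label{main}
Let $\beta>0$, let $V$ be a real analytic regular one-cut potential, and let $E\in(-1,1)$. There are operators $\mathcal D_{k,j}\in\mathcal A_j$, depending only on $\beta,V,E$, such that (\ref{exp}) holds for all $n$ and $c$. Precisely, for every $A>0$, the sum of the terms with $\alpha_k+j<A$ differs from $R_N$ by $\OO(N^{-A})$
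\begin{itemize}
\item[(i)] as a tempered distribution on $\mathbb R^n$;
\item[(ii)] pointwise, with all derivatives, uniformly on compact subsets of $\{x_1<\dots<x_n\}$.
\end{itemize}
The errors are locally uniform in $E$. Each $\sigma_k$ is a $k$-th harmonic that depends only on $\beta,n,c$ and is smooth on $\{x_1<\dots<x_n\}$. Moreover $\sigma_0(f)=\E F_f$ for the ${\rm Sine}_\beta$ process.
\end{thm}

\begin{proof}
\emph{A formal solution.} Follow (I) and then (S), and fix $k$. Regard $\sigma_k$ as one vector with a component for each $(n,c)$, so that the operators obtained below do not depend on $(n,c)$. By (\ref{Dl}), the space $\mathcal A_j\sigma_k$ is finite-dimensional. By (\ref{Sexp}), it contains $\sigma_{k,j}$ for $j\ge1$. Consider the triangular system, which does not involve $N$,
\begin{equation}\label{formal}
\dot r_{k,j}=\sum_{i=0}^j\mathcal B_i(t)\,r_{k,j-i}\quad(t\ge0),\qquad r_{k,0}\in\mathbb C\sigma_k,\quad r_{k,j}\in\mathcal A_j\sigma_k\ \ (j\ge1).
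\end{equation}
The diagonal blocks of its propagator are $\exp(\Omega_0(t)-\Omega_0(t'))$, and the coefficients of $\Omega_0$ are $\OO(\log M)$. So the propagator of any finite part of the system grows at most polynomially in $M$. By Proposition \ref{scale} and (\ref{Sexp}), the functions $(M/4\pi)^{\alpha_k}M^j\sigma_{k,j}$ satisfy (\ref{formal}) up to $\OO(e^{-\varepsilon M})$. Variation of constants from $t=\infty$ gives a unique solution with
\begin{equation}\label{match}
r_{k,j}(t)=(M/4\pi)^{\alpha_k}M^j\sigma_{k,j}+\OO(e^{-\varepsilon M}).
\end{equation}

We claim that, with $[\tau^j]$ denoting a coefficient,
\begin{equation}\label{top}
r_{k,j}(t)\equiv(2\pi)^{-\alpha_k}[\tau^j]\exp\Big(\sum_{i\ge0}\tau^i\Omega_i(t)\Big)\sigma_k\pmod{\mathcal A_{j-1}\sigma_k}.
\end{equation}
On these quotients the $D_l$ commute and $D_0=-2\pi ik$, so by (\ref{floweq}) the right hand side solves (\ref{formal}). By (\ref{ginf}) and Proposition \ref{scale}, up to errors $\OO(e^{-\varepsilon M})$, we have $e^{\Omega_0}\equiv(M/2)^{\alpha_k}$ and $\Omega_i\equiv M^i\mathcal C_i/i$ for $i\ge1$. The recursion in (\ref{Sexp}) then shows that the right hand side satisfies (\ref{match}). The claim follows by uniqueness. In particular
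\begin{equation}\label{r0}
r_{k,0}(0)=e^{-2\pi ik\mu(E)}\big(4\pi\rho(E)(1-E^2)\big)^{-\alpha_k}\sigma_k .
\end{equation}

\emph{Proof of (i).} Given $A$, take $k_0$ and $j_0$ large and put
\[
Z_t=R_t-\sum_{|k|\le k_0}\sum_{j\le j_0}(-1)^ke^{2\pi ikNq}N^{-\alpha_k-j}r_{k,j}(t),\qquad 0\le t\le t_*,
\]
where $t_*$ corresponds to $M=\log^2N$. By Corollary \ref{RS}, Proposition \ref{small} and (\ref{match}), we have $Z_{t_*}=\OO(N^{-A})$. By Proposition \ref{flow} and (\ref{formal}),
\[
\partial_tZ_t=\dot\Omega_0Z_t+\sum_{1\le j\le j_0}N^{-j}\mathcal B_jZ_t+\OO(N^{-A}),
\]
apart from a jump $\OO(N^{-\infty})$ at $t=1$. For $t<t'$, the propagator $\exp(\Omega_0(t)-\Omega_0(t'))$ is convolution with a Gaussian in the direction $\mathbf 1$. Its mean is bounded. Its variance is $g_{00}(t)-g_{00}(t')$, which is non-negative by (\ref{mono}) and is $\OO(\log\log N)$. So it increases Schwartz seminorms by at most a power of $\log N$.

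If $Z_t=\OO(N^{-\gamma})$ uniformly in $t$, variation of constants from $t_*$ now gives $Z_t=\OO(N^{-\min(\gamma+1,A)+1/2})$. Starting from $\gamma=-n-1$, we reach $Z_0=\OO(N^{-A+1/2})$. Since $A$ is arbitrary, this and (\ref{r0}) prove (i).

\emph{Identification of $\sigma_0$.} By (i) with $c=1$, the number of particles in a bulk interval of length $1/N$ has bounded moments of all orders. For compactly supported $f$, the variable $F_f$ is bounded by a power of such a count, and is a continuous function of a simple configuration. In the Gaussian case the configuration converges in law to ${\rm Sine}_\beta$ \cite[Th.~1]{VV09}. This identifies $\sigma_0=\lim R_N$.

\emph{Proof of (ii).} Consider vector fields $\psi=N^{-1}\varphi(N(y-y_0))$, with $y_0$ near $E$ and $\varphi$ in a bounded subset of $C_c^\infty$. The function $\Delta\psi(y,y')$ is $\OO(1/(1+N|y-y'|))$, and vanishes unless $y$ or $y'$ lies in the support of $\psi$. The same is true of its derivatives along such fields. By the moment bound just noted, every moment of $\mathcal J_\psi$ and of its derivatives along such fields is at most a power of $\log N$.

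If $f$ is supported in a small box in $\{x_1<\dots<x_n\}$, then $F_{\partial f/\partial x_a}=\partial_\psi F_f$ for a field of this kind. Repeated use of (\ref{ibp}) gives $|R_N(\partial^pf)|\le C_pN^{n+1}\|f\|_\infty$ for every multi-index $p$. So every derivative of $R_N$ is $\OO(N^{n+1})$ on the box, and on its translates by $a\mathbf 1$ with $|a|\le\sqrt N$.

By (i), $\sigma_k$ is a bounded multiple of $N^{\alpha_k}\Pi_kR_N$, up to $\OO(N^{-1})$. Here $\Pi_k$ is convolution with a Schwartz function in the direction $\mathbf 1$. For $\chi$ smooth and supported in the box, there is therefore a $b$ such that, for all $p$ and all $|\kappa|\ge1$,
\[
|\widehat{\chi\sigma_k}(\kappa)|\le C_pN^b|\kappa|^{-p}+CN^{-1}|\kappa|^b .
\]
Choosing $N$ to be a large power of $|\kappa|$, and then $p$ large, shows that $\chi\sigma_k$ is smooth. The remainder $Z$ in (i) now satisfies both $|\widehat{\chi Z}|\le CN^{-A}(1+|\kappa|)^{b'}$ for some $b'$, and $|\widehat{\chi Z}|\le C_pN^{n+1}|\kappa|^{-p}$ for all $p$. Use the first bound for $|\kappa|\le N^\delta$, with $\delta$ small, and the second otherwise. Every derivative of $\chi Z$ is then $\OO(N^{-A+1})$. As $A$ is arbitrary, (ii) follows.
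\end{proof}

\section{Functional form of the leading corrections}\label{S5}

\subsection{The oscillatory terms of the density}
\begin{prop}\label{amp}
For $n=1$ and $k\ge1$,
\[
\sigma_{\pm k}(x)=\gamma_ke^{\pm2\pi ikx},\qquad \gamma_k=\prod_{j=1}^k\frac{\Gamma(1+2j/\beta)}{\Gamma(1-2(j-1)/\beta)} .
\]
\end{prop}

\begin{proof}
By (\ref{Sm}), the coefficient of $e^{-2\pi ikx}$ in $S_m$ is $\E e^{2\pi iks_0}$. By Proposition \ref{local} we may compute it with any proper law.

Take $M=\log^2N$ and $m=M/N$. On increasing sequences with $s_{i+N}=s_i+N$ consider the weight
\[
\prod_{i=1}^N\Big(e^{-\beta m(s_i-i)^2}\prod_{j>i}\big(1-e^{-2m(s_j-s_i)}\big)^\beta\Big)
\ \propto\ e^{-\beta M\bar s^2}\prod_{1\le i<j\le N}e^{\beta w((s_j-s_i)/N)} .
\]
Here $\bar s=\frac1N\sum_{i=1}^N(s_i-i)$, and $w(y)=My(1-y)+\sum_{p\in\mathbb Z}\log(1-e^{-2M|y+p|})$ for $0<y<1$. For $l\ne0$ the $l$-th Fourier coefficient of this function is
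\[
-\frac M2\sum_{p\in\mathbb Z}\frac1{M^2p^2+\pi^2l^2}=-\frac{\coth(\pi^2l/M)}{2l},
\]
so it is (\ref{wC}) up to a constant. Thus $\bar s$ is Gaussian with variance $1/(2\beta M)$ and is independent of the differences of the $y_i=s_i/N$, which are distributed as in (C). The law is proper for the same reasons as before. It is also invariant under $s_i\mapsto s_{i+1}-1$. Hence $\E e^{2\pi iks_0}=e^{-\pi^2k^2/(\beta M)}A_M$, where, with the expectation taken in (C),
\[
A_M=\frac1N\E\Big[\Theta\sum_le^{2\pi ikNy_l}\Big],\qquad\Theta=(-1)^{k(N+1)}\prod_le^{-2\pi iky_l}.
\]

Now let $M$ vary in $[0,\log^2N]$. By rotation invariance, $\E[\Theta F_f]=A_M\int f(x)e^{-2\pi ikx}dx$. Repeat the proof of Proposition \ref{flow} with $\Theta F_f$ in place of $F_f$. Equation (\ref{cov}) still holds because $v=0$. As $\psi=\T h$ has mean zero, the only new term is $N^{-1}\partial_\psi\Theta=-2\pi ikN^{-1}\nu(\psi)\Theta$. It is of the same type as the term $N^{-1}\nu(\psi^\sharp)$ in (\ref{rec}), and does not affect $\mathcal B_0$. Since $\mu=0$, we obtain for every $A$
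\[
\partial_MA_M=\big(-2\pi^2k^2\partial_Mg_{00}+\OO(N^{-1/2})\big)A_M+\OO(N^{-A}).
\]
At $M=0$ we have $\beta\pi^2g_{00}=-\log2\pi$, and $g_{00}$ decreases with $M$. By Poisson summation, (\ref{GC}) is the periodisation of $\frac1{\beta\pi^2}\log\coth\frac{M|y-y'|}2$ minus $1/(2\beta M)$. So $\beta\pi^2g_{00}=\log(2/M)+\OO(1/M)$ for large $M$. At $M=\log^2N$ it follows that
\begin{equation}\label{AM}
A_M=(M/4\pi)^{\alpha_k}A_0\,(1+o(1))+\OO(N^{-A+1}).
\end{equation}

It remains to evaluate $A_0$. Put $\alpha=2/\beta$. We use three standard facts about the monic Jack polynomials $P_\lambda$ with parameter $\alpha$ \cite[\S VI.10]{Ma95}. They are orthogonal for the circular $\beta$ ensemble. In $N$ variables, $P_{(k^N)}$ is the $k$-th power of the product of the variables. Finally, for $|\lambda|=r$ the coefficient of $P_\lambda$ in the power sum $p_r$ is
\[
r\alpha\prod_{(i,j)\in\lambda\setminus\{(1,1)\}}\big(\alpha(j-1)-(i-1)\big)\Big/\prod_{(i,j)\in\lambda}\big(\alpha(\lambda_i-j+1)+\lambda_j'-i\big).
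\]
Taking $\lambda=(k^N)$ gives, in terms of rising factorials,
\[
A_0=(-1)^{k-1}k\alpha\,(N-1)!\;\frac{\prod_{j=1}^{k-1}(-j\alpha)_N}{\prod_{j=1}^k(j\alpha)_N}=N^{-\alpha_k}\big(\gamma_k+o(1)\big).
\]
With (\ref{AM}) this gives $\E e^{2\pi iks_0}=(m/4\pi)^{\alpha_k}(\gamma_k+o(1))$. Comparison with (\ref{Sexp}) gives $\sigma_{-k}$, and $\sigma_k$ is its complex conjugate.
\end{proof}

\begin{cor}\label{rate}
For every $\beta>0$, the density of (\ref{pdf}) satisfies
\begin{equation}\label{dens}
\frac{\rho_{(1),N}(E)}{N\rho(E)}=1-\frac{\mu'(E)}{N\rho(E)}+2\sum_{1\le k\le\sqrt\beta}(-1)^k\gamma_k\frac{\cos2\pi k(Nu(E)-\mu(E))}{\big(4\pi N\rho(E)(1-E^2)\big)^{2k^2/\beta}}+\OO\big(N^{-\min(2,\,1+2/\beta)}\big).
\end{equation}
For all $n$ and $c$ we have $R_N=\sigma_0+\OO(N^{-\min(1,2/\beta)})$. Already for $n=1$ this order cannot be improved, at any $E$ if $\beta\ge2$, and at any $E$ with $\mu'(E)\ne0$ if $\beta<2$.
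\end{cor}

\begin{proof}
Since $\mathcal A_0\sigma_0=0$, equation (\ref{top}) gives $r_{0,1}=\mu_1D_1\sigma_0$. For $n=1$ this is the constant $-\mu'(E)/\rho(E)$. The rest follows from Theorem \ref{main} and Proposition \ref{amp}, because $\gamma_1=\Gamma(1+2/\beta)\ne0$.
\end{proof}

\subsection{The non-oscillatory $1/N^2$ correction}
Let $R_N^{(0)}$ denote the $k=0$ series in (\ref{exp}). By Theorem \ref{main} it is the expansion of $\Pi_0R_N$, that is, of $R_N$ after a smooth average over the position of the origin.

\begin{prop}\label{second}
There is a change of the unfolded variable, of the form $x\mapsto x+\lambda_1x/N+(\lambda_2x+\lambda_3x^2)/N^2$ and independent of $n$ and $c$, after which
\begin{equation}\label{sec}
R_N^{(0)}=\sigma_0-\frac{\Lambda(E)}{6\beta N^2}D_1(D_1+1)\sigma_0+\OO(N^{-3}),
\end{equation}
with $\Lambda$ given by (\ref{Lam}). In this variable the non-oscillatory density is $1+\OO(N^{-3})$. For $|1-\xi|\le1$, the non-oscillatory generating function of the spacing distributions is
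\begin{equation}\label{fsV}
\mathcal P_\beta(s;\xi)-\frac{\Lambda(E)}{6\beta N^2}\frac{d^2}{ds^2}\Big(s^2\mathcal P_\beta(s;\xi)\Big)+\OO(N^{-3}).
\end{equation}
\end{prop}

\begin{proof}
The space $\mathcal A_1\sigma_0$ is spanned by $D_1\sigma_0$. So (\ref{top}) determines $r_{0,2}$ up to a real multiple of $D_1\sigma_0$, and for some real $\lambda$
\[
R_N^{(0)}=\exp\Big(\frac{\mu_1D_1}N+\frac{\lambda D_1+\mu_2D_2}{N^2}\Big)\Big(1+\frac{g_{11}}{2N^2}D_1(D_1+1)\Big)\sigma_0+\OO(N^{-3}).
\]
The operator $D_l$ generates the push-forward along the vector field $x^l\partial_x$. So to this order the exponential is a change of variable of the stated form.

By (\ref{G}), with $\delta=X(u)-X(u')$, we have $\beta\pi^2g=\log(2(u-u')/\delta)+\delta^2/12+\OO(\delta^4)$. Writing $\{\cdot,\cdot\}$ for the Schwarzian derivative,
\[
-6\beta\pi^2g_{11}=\{X,u\}+\Big(\frac{dX}{du}\Big)^2=\frac1{\rho^2}\Big(\{X,y\}+\Big(\frac{dX}{dy}\Big)^2-\{u,y\}\Big).
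\]
For $X=\operatorname{artanh}y$ we have $\{X,y\}=2/(1-y^2)^2$. Hence $g_{11}/2=-\Lambda/(6\beta)$, which is (\ref{sec}). For $n=1$ we have $(D_1+1)1=0$. For $n=2$, the operator $D_1$ acts on functions of $s=x_2-x_1$ as $-(s\partial_s+2)$, so that $D_1(D_1+1)=\partial_s^2s^2$.
\end{proof}

\begin{remark} ${}$\\
1.~In the Gaussian case $\mu(E)=(2/\beta-1)\arcsin(E)/(2\pi)$. Then (\ref{dens}) agrees with (\ref{gue}), and for even $\beta$ it reproduces the amplitudes and phases found in \cite{DF06} by steepest descent. Neither result was used above. Since $\mu'$ does not vanish for $\beta\ne2$, the rate in Corollary \ref{rate} is attained in the Gaussian case for all $\beta$ and $E$.\\
2.~Comparing (\ref{fsV}) with (\ref{fs}), we see that when $\Lambda>0$ the correction is that of a circular ensemble of size $N/\sqrt{\Lambda(E)}$. This is analogous to the effective matrix size proposed for the Riemann zeros in \cite{BBLM06}. In the Gaussian case $\Lambda(E)=(8+3E^2)/(16(1-E^2)^3)$.\\
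3.~The proof also explains the constant in (\ref{fs}). The coefficient $g_{11}$ is the regular part of the variance of the relative density, and a small random change of density acts at second order by $D_1(D_1+1)$. For the circular $\beta$ ensemble, (\ref{GC}) with $M=0$ gives $g_{11}/2=-1/(6\beta)$.\\
4.~We have not evaluated $\sigma_k$ for $k\ne0$ and $n\ge2$, and we have not treated potentials with several cuts.
\end{remark}

\appendix
\section*{Appendix A}
Here we prove Proposition \ref{apriori}. The argument is standard, and is included to show uniformity in $M$. Let $\ell$ stand for any fixed power of $\log N$.

Put $\zeta=V-w*\rho$, normalised to vanish on the support. Then $\zeta\ge0$, and $\zeta\ge\varepsilon/(1+M)$ at distance at least $\delta$ from the support. For (S) this follows from the computation below (\ref{rhoS}), and for (I) from linearity in $t$. For unordered particles the PDF is
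\[
Z^{-1}\exp\Big(\frac\beta2\iint_{y\ne y'}w(y-y')\,d\nu\,d\nu-\sum_l(\beta N\zeta+U)(y_l)\Big).
\]
Jensen's inequality with respect to $\rho^{\otimes N}$ gives $\log Z\ge-N\ell$.

Let $w_N=w+\frac12\log(1+(Ny)^{-2})$, with the added term periodised for (C). This term is positive, has integral $\pi/N$, and has Fourier transform $\pi(1-e^{-|\kappa|/N})/|\kappa|$. Also $|w_N(0)|\le\ell$. Hence the double integral above is at most $\iint w_N\,d\nu\,d\nu+N\ell$. In all three families $-\hat w(\kappa)\ge\pi/|\kappa|$ for $\kappa\ne0$. The PDF is therefore at most $\exp(-\beta\mathcal E/4+N\ell)$, where
\[
\mathcal E=\int|\hat\nu(\kappa)|^2e^{-|\kappa|/N}\frac{d\kappa}{|\kappa|},
\]
with the corresponding sum for (C). The particles lie in a set of length at most $\ell$. So $\mathcal E\le N^{1.1}$ with probability $1-\OO(N^{-\infty})$. Esseen's smoothing inequality, or the Erd\H os--Tur\'an inequality for (C), states that
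\[
\sup_I|\nu(I)|\le C\int_{|\kappa|\le N}|\hat\nu(\kappa)|\frac{d\kappa}{|\kappa|}+C\|\rho\|_\infty .
\]
Use $|\hat\nu(\kappa)|\le N\ell|\kappa|$ for $|\kappa|\le N^{-2}$, and the Cauchy--Schwarz inequality elsewhere. This gives the bound $N^{2/3}$.

For the second assertion, fix all particles but one, say $y_1$, and put $\nu'=\nu-\delta_{y_1}$. The conditional density of $y_1$ is proportional to $\exp(\beta w*\nu'-\beta N\zeta-U)$. With probability $1-\OO(N^{-\infty})$ we have $\sup_I|\nu'(I)|\le N^{2/3}+1$. Integration by parts then gives
\[
w*\nu'\le w_N*\nu'+\pi\|\rho\|_\infty\le N^{0.7},\qquad \int(w*\nu')\rho\ge-N^{0.7}.
\]
By Jensen's inequality the conditional normalisation is at least $e^{-CN^{0.7}}$. So $y_1$ lies at distance at least $\delta$ from the support with conditional probability at most $\exp(CN^{0.7}-\varepsilon N/(1+M))$. This is $\OO(N^{-\infty})$, and a union bound over the particles completes the proof.

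\small
\begin{thebibliography}{99}
\bibitem{As26} T.~Assiotis, \emph{BKT transition for ${\rm Sine}_\beta$}, arXiv:2610.13484.
\bibitem{BFG15} F.~Bekerman, A.~Figalli and A.~Guionnet, \emph{Transport maps for $\beta$-matrix models and universality}, Comm. Math. Phys. \textbf{338} (2015), 589--619.
\bibitem{BBLM06} E.~Bogomolny, O.~Bohigas, P.~Leboeuf and A.G.~Monastra, \emph{On the spacing distribution of the Riemann zeros: corrections to the asymptotic result}, J. Phys. A \textbf{39} (2006), 10743--10754.
\bibitem{Bo24} F.~Bornemann, \emph{Asymptotic expansions of the limit laws of Gaussian and Laguerre (Wishart) ensembles at the soft edge}, arXiv:2403.07628.
\bibitem{BG13} G.~Borot and A.~Guionnet, \emph{Asymptotic expansion of $\beta$ matrix models in the one-cut regime}, Comm. Math. Phys. \textbf{317} (2013), 447--483.
\bibitem{BGK16} G.~Borot, A.~Guionnet and K.K.~Kozlowski, \emph{Asymptotic expansion of a partition function related to the sinh-model}, arXiv:1412.7721.
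\bibitem{BEY12} P.~Bourgade, L.~Erd\H os and H.-T.~Yau, \emph{Bulk universality of general $\beta$-ensembles with non-convex potential}, J. Math. Phys. \textbf{53} (2012), 095221.
\bibitem{BEY14} P.~Bourgade, L.~Erd\H os and H.-T.~Yau, \emph{Universality of general $\beta$-ensembles}, Duke Math. J. \textbf{163} (2014), 1127--1190.
\bibitem{BH26} P.~Bourgade and J.~Huang, \emph{Loop equations characterize random matrix statistics}, arXiv:2607.07617.
\bibitem{BMS11} A.~Brini, M.~Mari\~no and S.~Stevan, \emph{The uses of the refined matrix model recursion}, J. Math. Phys. \textbf{52} (2011), 052305.
\bibitem{DKMVZ99} P.~Deift, T.~Kriecherbauer, K.T.-R.~McLaughlin, S.~Venakides and X.~Zhou, \emph{Uniform asymptotics for polynomials orthogonal with respect to varying exponential weights and applications to universality questions in random matrix theory}, Comm. Pure Appl. Math. \textbf{52} (1999), 1335--1425.
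\bibitem{DF06} P.~Desrosiers and P.J.~Forrester, \emph{Hermite and Laguerre $\beta$-ensembles: asymptotic corrections to the eigenvalue density}, Nucl. Phys. B \textbf{743} (2006), 307--332.
\bibitem{EM03} N.M.~Ercolani and K.T.-R.~McLaughlin, \emph{Asymptotics of the partition function for random matrices via Riemann--Hilbert techniques and applications to graphical enumeration}, Int. Math. Res. Not. (2003), 755--820.
\bibitem{Fo22} P.J.~Forrester, \emph{Global and local scaling limits for the $\beta=2$ Stieltjes--Wigert random matrix ensemble}, arXiv:2011.11783.
\bibitem{FFG06} P.J.~Forrester, N.E.~Frankel and T.M.~Garoni, \emph{Asymptotic form of the density profile for Gaussian and Laguerre random matrix ensembles with orthogonal and symplectic symmetry}, J. Math. Phys. \textbf{47} (2006), 023301.
\bibitem{FS25} P.J.~Forrester and B.-J.~Shen, \emph{Finite size corrections in the bulk for circular $\beta$ ensembles}, arXiv:2505.09865.
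\bibitem{GFF05} T.M.~Garoni, P.J.~Forrester and N.E.~Frankel, \emph{Asymptotic corrections to the eigenvalue density of the GUE and LUE}, J. Math. Phys. \textbf{46} (2005), 103301.
\bibitem{Ha81} F.D.M.~Haldane, \emph{Effective harmonic-fluid approach to low-energy properties of one-dimensional quantum fluids}, Phys. Rev. Lett. \textbf{47} (1981), 1840--1843.
\bibitem{Jo98} K.~Johansson, \emph{On fluctuations of eigenvalues of random Hermitian matrices}, Duke Math. J. \textbf{91} (1998), 151--204.
\bibitem{KR80} S.~Karlin and Y.~Rinott, \emph{Classes of orderings of measures and related correlation inequalities I}, J. Multivariate Anal. \textbf{10} (1980), 467--498.
\bibitem{Ma95} I.G.~Macdonald, \emph{Symmetric functions and Hall polynomials}, 2nd ed., Oxford University Press, 1995.
\bibitem{Sh14} M.~Shcherbina, \emph{Change of variables as a method to study general $\beta$-models: bulk universality}, J. Math. Phys. \textbf{55} (2014), 043504.
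\bibitem{TK14} Y.~Takahashi and M.~Katori, \emph{Oscillatory matrix model in Chern--Simons theory and Jacobi-theta determinantal point process}, arXiv:1312.5848.
\bibitem{VV09} B.~Valk\'o and B.~Vir\'ag, \emph{Continuum limits of random matrices and the Brownian carousel}, Invent. Math. \textbf{177} (2009), 463--508.
\end{thebibliography}

\end{document}
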